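# Every Ramsey set is Ramsey on every sphere larger than its circumsphere

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $A$ be a Euclidean Ramsey set of circumradius $\rho$. We prove that for every $R>\rho$ and every $r$, each $r$-colouring of a sphere of radius $R$ and sufficiently large dimension contains a monochromatic congruent copy of $A$. This proves Graham's conjecture that Ramsey sets are sphere-Ramsey, with the best possible condition on the radius. The proof reduces every Ramsey set to the orbit-gluing theorem of Kříž and Kanellopoulos–Karamanlis, applied to a non-transitive action of a finite 2-group.

## 1. Introduction

Write $Z\to_r A$ if every $r$-colouring of $Z$ contains a monochromatic congruent copy of $A$. A finite set $A$ is *Ramsey* if for every $r$ there is $n$ with $\mathbb R^n\to_r A$. Every Ramsey set lies on a sphere [1]. Its *circumradius* $\rho(A)$ is the least radius of such a sphere.

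Following [13], call $A$ *sphere-Ramsey* if for every $r$ some sphere $S$ satisfies $S\to_r A$. Call it *nearcircumsphere-Ramsey* (*ncs-Ramsey*) if the radius of $S$ can be any prescribed $R>\rho(A)$. Graham conjectured that every Ramsey set is sphere-Ramsey [4, Conjecture 11.3.5].

As reported in [13], Reiher attributes to Graham the stronger "radius conjecture" that all finite spherical sets are ncs-Ramsey. Some spherical sets are not Ramsey [14], so what remains of that conjecture is whether all Ramsey sets are ncs-Ramsey. This possibility is raised in [13].

### Previous results

A finite set is *(solvable) transitive* if a (solvable) group of isometries acts transitively on it. It is *(solvable) subtransitive* if it is congruent to a subset of such a set. The ncs-Ramsey property was known for:

- two-point sets (Graham [3], Lovász [9]);
- bricks (Frankl and Rödl [2]);
- simplices (Matoušek and Rödl [11]);
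- solvable transitive sets (Pálvölgyi [13]).

An appendix to [13], which its author describes as unverified, also claims it for all regular polytopes.

OpenAI [12] recently announced an algebraic characterization of Ramsey sets. Sagdeev [15] remarks that it seems possible to deduce from [12] that every Ramsey set has Ramsey witnesses $Z$, which would imply Graham's conjecture, but that to his knowledge this has not been stated as a theorem. That statement places no bound on the radius.

### New results

**Theorem 1.** *Let $A$ be a Ramsey set, let $R>\rho(A)$, and let $r\in\mathbb N$. There is a finite set $Z$ on a sphere of radius $R$ such that $Z\to_r A$. Moreover, $Z$ can be chosen to be Ramsey.*

Thus Ramsey, sphere-Ramsey and ncs-Ramsey are equivalent. One cannot in general take $R=\rho(A)$: colouring a sphere by the sign of the first nonzero coordinate separates all antipodal pairs.

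We also answer both versions of a problem posed in the introduction of [13].

**Theorem 2.** *If $A$ is (solvable) subtransitive and $R>\rho(A)$, then $A$ is congruent to a subset of a (solvable) transitive set of circumradius less than $R$.*

### Method and credits

Kanellopoulos and Karamanlis [6], refining Kříž [7], show that all orbits of a finite solvable group can be made monochromatic simultaneously. The action need not be transitive. Pálvölgyi [13] showed that Kneser-type theorems allow this to be done with almost no increase in radius. Section 3 proves the case we need.

Our main task is to construct, for an arbitrary Ramsey set $A$, a set $X$ of radius close to $\rho(A)$ with an action of a 2-group. The orbits are indexed by a Hales–Jewett cube, and each combinatorial line lifts to a congruent copy of $A$.

We start from a variant of the criterion in [12], which we prove directly. The idea of preparing for every possible number of variable positions in a Hales–Jewett line is also from [12]. The networks in Section 4 are inspired by Manners' construction of arithmetic circuits from iterated Cauchy–Schwarz [10].

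Besides textbook facts, the proofs use only the following three results.

- **Hales–Jewett [5].** For all $k,r$ there is $M$ such that every $r$-colouring of $[k]^M$ has a monochromatic combinatorial line.
- **Lovász [8].** Every $r$-colouring of the $m$-subsets of $[2m+r-1]$ gives two disjoint sets the same colour.
- **Product theorem [1].** Cartesian products of Ramsey sets are Ramsey.

## 2. Notation and a necessary condition

A *2-group* is a finite group whose order is a power of 2. An *involution* is a permutation whose square is the identity. If $G$ and $H$ permute finite sets $I$ and $J$, the maps
$$(i,j)\mapsto(gi,h_ij),\qquad g\in G,\ h_i\in H,$$
form the wreath product $H\wr G$. It is a 2-group if $G$ and $H$ are, and solvable if they are. A *signed set* is a finite set with a function $s$ to $\{\pm1\}$.

Let $V$ be the space of affine functions $u(a)=u_0+\langle\nabla u,a\rangle$ on $\mathbb R^d$. Identify $u$ with $(u_0,\nabla u)\in\mathbb R^{d+1}$, and real numbers with constant functions.

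A *measure* is a finitely supported function $\sigma:V\to\mathbb R$. The unit mass at $u$ is $[u]$. Put
$$Q_\sigma(a)=\sum_u\sigma(u)u(a)^2,\qquad \|\sigma\|=\sum_u|\sigma(u)|(1+|u|^2).$$
Call $\sigma$ *balanced on* a finite set $A\subset\mathbb R^d$ if $\sum_{u:\,u(a)=t}\sigma(u)=0$ for all $a\in A$ and $t\in\mathbb R$. Consider the following condition.

> $(*)$ There is a measure $\sigma$, balanced on $A$, such that the homogeneous quadratic part of $Q_\sigma(a)$ is $|a|^2$.

This condition is preserved when we restrict the functions to the affine hull of $A$. One-point sets are trivial, so from now on $A=\{a_1,\dots,a_k\}$ has $k\ge2$ points and affinely spans $\mathbb R^d$.

**Lemma 3.** *Every Ramsey set satisfies $(*)$. Whenever $(*)$ holds, $\sigma$ can be chosen integer-valued.*

*Proof.* Let $F$ be the real vector space with basis $e_{i,t}$, where $i\in[k]$ and $t\in\mathbb R$. Condition $(*)$ says that $(0,I_d)$ lies in the span of the vectors
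$$\Big(\sum_i e_{i,u(a_i)},\ \nabla u\,\nabla u^{\mathsf T}\Big)\in F\oplus\mathbb R^{d\times d}\qquad(u\in V).$$
If it does not, there are functions $f_i:\mathbb R\to\mathbb R$ and a linear functional $\varphi$ with $\varphi(I_d)=1$ such that
$$\sum_i f_i(u(a_i))=\varphi(\nabla u\,\nabla u^{\mathsf T})\qquad(u\in V).$$
For $x\in\mathbb R^n$ put $F_i(x)=\sum_l f_i(x_l)$. Taking $u$ constant gives $\sum_iF_i(x)=0$.

A congruent copy of $A$ has the form $x^{(i)}=(u_l(a_i))_{l\le n}$, with $\sum_l\nabla u_l\nabla u_l^{\mathsf T}=I_d$. Hence
$$\sum_i\big(F_i(x^{(i)})-F_i(x^{(1)})\big)=1.$$
In the manner of [1], colour $x$ by $(\lfloor kF_i(x)\rfloor\bmod 2k)_{i\le k}$. In a monochromatic copy, each summand would be at distance less than $1/k$ from an even integer. This is impossible, so $A$ is not Ramsey.

For the second assertion, balanced measures on a fixed finite support are the solutions of a homogeneous linear system with integer coefficients. Thus $\sigma=\sum c_t\sigma_t$, with $c_t>0$ and each $\sigma_t$ balanced and integer-valued. Replace $c_t\sigma_t$ by $\sum_u\sigma_t(u)[\sqrt{c_t}\,u]$. ∎

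If $(*)$ holds, then $Q_\sigma$ vanishes on $A$, so $A$ is spherical. Placing its circumcentre at the origin gives $Q_\sigma=Q$, where
$$Q(a):=|a|^2-\rho^2,\qquad \rho=\rho(A).$$

Subtransitive sets satisfy $(*)$ directly. For an orbit $Gy_0$ of a finite orthogonal group, take
$$\sigma=\frac1{|G|}\sum_{g\in G}\sum_l\Big([y\mapsto(gy)_l]-[(gy_0)_l]\Big).$$

## 3. Gluing the orbits of a 2-group

**Proposition 4.** *Let $X$ be a finite subset of the sphere of radius $R_X$ about the origin, invariant under a 2-group $\Gamma$ of orthogonal maps. For every $R>R_X$ and every $r$, there is a set $Z$ on a sphere of radius $R$ about the origin with the following properties.*

1. *$Z$ is a finite product of scaled copies of $X$ and single points.*
2. *For every $r$-colouring $c$ of $Z$ there is an isometric embedding $f:X\to Z$ such that $c\circ f$ is constant on each $\Gamma$-orbit.*

*Proof.* Call an equivalence relation $E$ on $X$ *gluable* if the statement holds, for all $R>R_X$ and all $r$, with $E$-classes in place of orbits. Equality is gluable: take $Z=X\times\{\sqrt{R^2-R_X^2}\}$.

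Let $E$ be gluable. We first record the form of Shelah's lemma used in [6, Lemma 3.1]. Given $n$, $r$ and $R'>R_X$, there are sets $Z_1,\dots,Z_n$ of radius $R'$, each as in (1), with the following property. Every $r$-colouring $c$ of their product admits isometric embeddings $f_l:X\to Z_l$ for which
$$c'(x_1,\dots,x_n):=c(f_1(x_1),\dots,f_n(x_n))$$
depends only on the $E$-classes of the $x_l$.

Indeed, choose $Z_1,\dots,Z_{n-1}$ inductively for $r^{|X|}$ colours, and $Z_n$ for $r^{|Z_1|\cdots|Z_{n-1}|}$ colours. Obtain $f_n$ from the colouring $z\mapsto c(\cdot,z)$. Then obtain the other embeddings from the colouring $\mathbf z\mapsto(c(\mathbf z,f_n(x)))_{x\in X}$.

Now suppose that $g\in\Gamma$ preserves $E$ and that $y\in X$ satisfies $g^2y\mathrel Ey$. We claim that merging the classes of $y$ and $gy$ gives a gluable relation.

Take $n=2m+r-1$, with $m$ so large that $R'=R\sqrt{2m/n}>R_X$. The set $Z=(2m)^{-1/2}\prod_lZ_l$ has radius $R$. Given a colouring of $Z$, obtain $f_l$ and $c'$ as above. For an $m$-set $I\subset[n]$, let $y^I\in X^n$ equal $gy$ on $I$ and $y$ elsewhere. By Lovász's theorem, $c'(y^I)=c'(y^{I'})$ for some disjoint $I,I'$.

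Let $W(x)\in X^n$ equal $gx$ on $I$, $x$ on $I'$, and $y$ elsewhere. Then
$$f(x)=(2m)^{-1/2}\big(f_l(W(x)_l)\big)_{l\le n}$$
is an isometric embedding. Its colour is constant on $E$-classes because $g$ preserves $E$. Also $W(y)=y^I$, while $W(gy)$ is coordinatewise $E$-equivalent to $y^{I'}$. This proves the claim.

Finally, take a chain $1=\Gamma_0\triangleleft\dots\triangleleft\Gamma_h=\Gamma$ with successive indices 2. For $g\in\Gamma_t\setminus\Gamma_{t-1}$, each $\Gamma_t$-orbit has the form $\Gamma_{t-1}y\cup g\Gamma_{t-1}y$. Merge these pairs one at a time. Every intermediate relation is preserved by $g$, and $g^2\in\Gamma_{t-1}$, so the claim applies at each step. ∎

## 4. Networks

This section builds a combinatorial device, independent of $A$, that will let us replace arbitrary permutations by elements of a 2-group.

A function from $\{0,1\}^n$ to a real vector space is *affine* if it has the form $\omega\mapsto x+\sum_t\omega_th_t$. This property is preserved by the substitution $\omega\mapsto\omega\oplus b$, where $\oplus$ is addition modulo 2. Write $|\omega|=\sum_t\omega_t$.

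Fix $K\ge3$. A *network* consists of the following data.

- A signed set $\Omega$ with involutions $\alpha_1,\dots,\alpha_K,\beta$ that **generate a 2-group**. The $\alpha_t$ reverse signs and define a free action $(\omega,v)\mapsto\alpha^\omega v$ of $(\{0,1\}^K,\oplus)$. The involution $\beta$ reverses the sign of every point it moves.
- A partition of the fixed points of $\beta$, called *terminals*, into sets called *ports*.
- A positive integer *multiplier* $\lambda(v)$ for each terminal $v$.

The *charge* of a port $p$ is $\sum_{v\in p}s(v)\lambda(v)^2$.

A *filling with port values* $(y_p)$ is a map $z$ from $\Omega$ to a real vector space such that:

- $\omega\mapsto z(\alpha^\omega v)$ is affine for every $v$;
- $z(\beta v)=z(v)$ for every $v$;
- $z(v)=\lambda(v)y_p$ whenever $v\in p$.

**Wiring.** Let $\Lambda$ be a signed set. For each port $p$, let $\gamma_p$ be an involution of $\Lambda$ that reverses the sign of every point it moves. Suppose that the $\gamma_p$ generate a 2-group. Give $\Omega\times\Lambda$ the product sign and set
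$$\alpha_t(v,b)=(\alpha_tv,b),\qquad
\beta(v,b)=\begin{cases}(\beta v,b)&\text{if $v$ is not a terminal},\\ (v,\gamma_pb)&\text{if }v\in p.\end{cases}$$
These maps lie in a wreath product of 2-groups, so we obtain a new network. Its ports are the sets $p\times\{b\}$ with $\gamma_pb=b$. They keep their multipliers, so their charges are multiplied by $s(b)$.

Fillings of the copies $\Omega\times\{b\}$, with port values $y_{p,b}$, combine to a filling of the new network provided that $y_{p,\gamma_pb}=y_{p,b}$ for all $p,b$.

An *$n$-gate* is a network whose ports are indexed by $\{0,1\}^n$, such that port $\omega$ has charge $(-1)^{|\omega|}q$ for some fixed $q\ne0$, and every affine function on $\{0,1\}^n$ gives the port values of a filling.

**Lemma 5.** *A 3-gate exists.*

*Proof.* The cube $\Omega=\{0,1\}^K$ is a $K$-gate: use sign $(-1)^{|\omega|}$, the coordinate flips as the $\alpha_t$, $\beta=\mathrm{id}$, singleton ports, and multipliers 1. It suffices to turn an $(n+1)$-gate into an $n$-gate when $n\ge3$.

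Write its ports as $(\omega,\eta)\in\{0,1\}^n\times\{0,1\}$. Take $\Lambda=\{0,1\}^n$ with sign $(-1)^{|b|}$. For $\omega\ne0$, let $\gamma_{(\omega,1)}$ flip $b_t$, where $t$ is the least index with $\omega_t=1$. Let all other $\gamma_p$ be the identity. These involutions commute, so we may wire with them.

Given an affine function $y$ on $\{0,1\}^n$, fill copy $b$ with the port values
$$y_{(\omega,\eta),b}=y(\omega\oplus b)+\eta\,y(b).$$
These are affine in $(\omega,\eta)$. If $\omega_t=\eta=1$, the value does not depend on $b_t$. Hence the fillings combine.

The new ports are of two types.

- Port $(\omega,0)$ of copy $b$ has value $y(\omega\oplus b)$ and charge $(-1)^{|\omega\oplus b|}q$.
- Port $(0,1)$ of copy $b$ has value $2y(b)$ and charge $-(-1)^{|b|}q$.

Double the multipliers in each port of the second type. Its value becomes $y(b)$ and its charge is multiplied by 4. For each $c\in\{0,1\}^n$, merge the $2^n$ ports of the first type having $\omega\oplus b=c$ with the port of the second type having $b=c$. The merged port has value $y(c)$ and charge $(-1)^{|c|}(2^n-4)q$. Since $n\ge3$, this is an $n$-gate. ∎

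**Lemma 6.** *Let $m\ge2$ be a power of 2. There is a network with a filling in $\mathbb R^m$, and with some ports designated as main ports, such that:*

1. *the main ports have values in $\{\pm1\}^m$ and nonzero total charge;*
2. *all other ports have values in $\{0,\pm e_1,\dots,\pm e_m\}$.*

*Proof.* Take a 3-gate with ports $(\omega,\eta)\in\{0,1\}^2\times\{0,1\}$. Let $\Lambda=[m]\times\{\pm1\}^m$, where $(l,\varepsilon)$ has sign $(-1)^l$. Put
$$(P_l,P_l')=\begin{cases}(00,11)&l\text{ even},\\(01,10)&l\text{ odd},\end{cases}
\qquad \Sigma_l(\varepsilon)=\sum_{t\le l}\varepsilon_te_t.$$
Let $\varepsilon^l$ be $\varepsilon$ with its $l$th sign changed. For $1\le l<m$ and every $\varepsilon$:

- let $\gamma_{(P_l,1)}$ exchange $(l,\varepsilon)$ and $(l+1,\varepsilon)$;
- let $\gamma_{(P'_l,1)}$ exchange $(l,\varepsilon)$ and $(l+1,\varepsilon^l)$.

The $\gamma_p$ move no other points. They are well defined because, for a given port, all relevant $l$ have the same parity.

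On $[m]$ they induce the group generated by $(12)(34)\cdots$ and $(23)(45)\cdots$. The product of these two involutions is an $m$-cycle, so this group has order dividing $2m$. On the second coordinate they act by sign changes. Hence the $\gamma_p$ lie in a wreath product of 2-groups, and we may wire with them.

In copy $(l,\varepsilon)$, give port $(\omega,\eta)$ the value $w(\omega)+\eta\,\Sigma_{l-1}(\varepsilon)$, where
$$w(P_{l-1})=w(P'_{l-1})=0,\qquad w(P_l)=\varepsilon_le_l,\qquad w(P'_l)=-\varepsilon_le_l.$$
This is affine because $w(00)+w(11)=w(01)+w(10)$. The first kind of exchange joins two ports of value $\Sigma_l(\varepsilon)$. The second joins two ports of value $\Sigma_l(\varepsilon^l)$. So the fillings combine.

The main ports are $(P_m,1)$ and $(P'_m,1)$ in the copies $(m,\varepsilon)$. Their values are sign vectors, and each has charge $-q$. Every other remaining port either has $\eta=0$, or is $(P_0,1)$ or $(P_0',1)$ in a copy with $l=1$. Its value is therefore as in (2). ∎

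## 5. Changing scale with a 2-group

From now on, $A$ satisfies $(*)$ and is centred at the origin.

A *word* is a sequence $U=(u_1,\dots,u_n)\in V^n$; its entries are its *letters*. Write $U(a)=(u_l(a))_l\in\mathbb R^n$ and $[U]=\sum_l[u_l]$. Thus $|U(a)|^2=Q_{[U]}(a)$.

A *move* is a pair $(W,W')$ of words of the same length for which there is a 2-group $\Delta$ of coordinate permutations with
$$W'(a_i)\in\Delta\,W(a_i)\qquad\text{for every }i\in[k].$$
The *measure of the move* is $[W']-[W]$. It is balanced on $A$.

We construct moves as follows. Let $S$ be a signed set with labels $u_p\in V$. Suppose that sign-reversing involutions $\iota_1,\dots,\iota_k$ generate a 2-group and satisfy
$$u_{\iota_ip}(a_i)=u_p(a_i)\qquad(p\in S,\ i\in[k]).\tag{1}$$
Then $\sum_ps(p)[u_p]$ is the measure of a move. Indeed, index both words by the positive points, and put $W'=(u_p)_p$ and $W=(u_{\iota_1p})_p$. Their values at $a_i$ differ by the permutation $\iota_i\iota_1$.

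**Proposition 7.** *Some move has a measure $\sigma_0$ with $Q_{\sigma_0}=c_0Q$, where $c_0$ is a nonzero integer.*

*Proof.* A *$j$-system* is a signed set $S$, with labels $u_p\in V$ and sign-reversing involutions $\iota_1,\dots,\iota_k$, such that:

- (a) $|u_{\iota_ip}(a_i)|=|u_p(a_i)|$ for all $p$ and $i$;
- (b) $\sum_ps(p)u_p^2=cQ$ for a nonzero integer $c$;
- (c) $\iota_1,\dots,\iota_j$ generate a 2-group.

The integer-valued measure from Lemma 3 gives a 0-system. Take $|\sigma(u)|$ points with label $u$ and the sign of $\sigma(u)$, and use balance at $a_i$ to choose $\iota_i$. We now turn a $(j-1)$-system into a $j$-system.

**Preparation.** Add pairs of oppositely signed points with label 0, each pair exchanged by every $\iota_i$. We may thus assume that there are $m$ points of each sign, where $m\ge2$ is a power of 2.

Let $G$ be the group of permutations of $S$ that either preserve all signs or reverse all signs. Let $P$ be a Sylow 2-subgroup of $G$ containing $\iota_1,\dots,\iota_{j-1}$. Identify $S$ with a vector space over $\mathbb F_2$ so that the sign is a character. The translations form a transitive elementary abelian subgroup of $G$, and $P$ contains a conjugate of it. Consequently, any two oppositely signed points are exchanged by a sign-reversing involution in $P$.

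Let $O_1,\dots,O_m$ be the orbits of $\iota_j$. Choose such an involution $\theta_l\in P$ exchanging the two points of $O_l$. For $p\in O_l$, define the linear form
$$T_p(x)=|u_p(a_j)|\,x_l\qquad(x\in\mathbb R^m).$$
By (a), the two points of $O_l$ have the same form.

Take the network $\Omega$ and filling $z$ of Lemma 6, with $K=k+1$. Choose $\ell_1,\dots,\ell_K\in V$ such that $\ell_t(a_j)=1$ for all $t$, and $\ell_i(a_i)=0$ for $i\in[k]\setminus\{j\}$.

**The new system.** Let $\tilde S=\Omega\times\{0,1\}\times S$, where $(v,e,p)$ has sign $s(v)(-1)^es(p)$.

In each orbit of the $\alpha_t$, choose a point $v_0$ and write $z(\alpha^\omega v_0)=x+\sum_t\omega_th_t$. Give $(\alpha^\omega v_0,0,p)$ the label
$$T_p(x)+\sum_t\omega_tT_p(h_t)\,\ell_t.\tag{2}$$
Give $(v,1,p)$ the label $\lambda(v)u_p$ if $v$ lies in a main port, and the constant label $T_p(z(v))$ otherwise.

Put $\tilde\iota_j(v,e,p)=(v,1-e,p)$. For $i\ne j$, put $\tilde\iota_i(v,0,p)=(\alpha_iv,0,p)$ and
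$$\tilde\iota_i(v,1,p)=\begin{cases}
(\beta v,1,p)&\text{if $v$ is not a terminal},\\
(v,1,\iota_ip)&\text{if $v$ lies in a main port},\\
(v,1,\theta_lp)&\text{if $v$ is another terminal and }z(v)\in\mathbb Re_l.
\end{cases}\tag{3}$$
In the last case use $l=1$ if $z(v)=0$. All these maps are sign-reversing involutions.

**Verification of (a).** At $a_j$, the labels of $(v,0,p)$ and $(v,1,p)$ both have absolute value $|T_p(z(v))|$. For a main port, this uses $z(v)\in\lambda(v)\{\pm1\}^m$.

Let $i\ne j$. The value of (2) at $a_i$ does not depend on $\omega_i$. In the first case of (3), the label is preserved because $z(\beta v)=z(v)$. In the second case, (a) is inherited from $S$. In the third, the label is preserved because $p\mapsto T_p(z(v))$ is constant on $O_l$ and zero elsewhere.

**Verification of (b).** The square of (2) has degree at most 2 in $\omega$. Since $K\ge3$, its alternating sum over $\{0,1\}^K$ vanishes. Thus the points with $e=0$ contribute nothing. The points in the first and third cases of (3) cancel in pairs. What remains is $-cQ$ times the total charge of the main ports, which is a nonzero integer multiple of $Q$.

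**Verification of (c).** The maps $\tilde\iota_1,\dots,\tilde\iota_j$ induce permutations of $\Omega\times\{0,1\}$ that lie in the 2-group $\langle\alpha_1,\dots,\alpha_K,\beta\rangle\wr(\mathbb Z/2)$. On the fibres $S$ they act by elements of $P$. Hence they lie in a wreath product of 2-groups.

By induction there is a $k$-system. To remove the absolute values, pass to $S\times\{\pm1\}$, giving $(p,\varepsilon)$ the sign $s(p)$ and the label $\varepsilon u_p$. Let the $i$th involution send $(p,\varepsilon)$ to $(\iota_ip,\varepsilon)$ if $u_{\iota_ip}(a_i)=u_p(a_i)$, and to $(\iota_ip,-\varepsilon)$ otherwise. These involutions generate a 2-group and satisfy (1), and the sum in (b) is doubled. ∎

We will use two families of moves. Again let $K=k+1$, and put $a_K=a_1$.

**Translates and dilates.** For $v\in V$ and $\lambda\in\mathbb Q$,
$$\sigma=\sum_u\sigma_0(u)[v+\lambda u]\tag{4}$$
is the measure of a move. We have $\sum_u\sigma_0(u)=0$. Also $\sum_u\sigma_0(u)u=0$, since this affine function vanishes on $A$. Therefore $Q_\sigma=\lambda^2c_0Q$.

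**Cubes.** For $v,w\in V$,
$$\sigma=\sum_{\omega\in\{0,1\}^K}(-1)^{|\omega|}\Big[v+|\omega|w+\sum_t(1-\omega_t)w(a_t)\Big]\tag{5}$$
is the measure of a move, because flipping $\omega_i$ satisfies (1). Here $Q_\sigma=0$, since $K\ge3$.

## 6. A positivity statement

We next show that combinations of moves can turn a positive measure on the constants into an almost positive measure describing a copy of $A$, at a radius close to $\rho$.

**Proposition 8.** *Let $R_0>\rho$ and $\delta>0$. There are rational-valued measures $\sigma,\pi,\nu$ such that:*

1. *$\sigma$ is a rational linear combination of measures of moves, and $Q_\sigma=Q$;*
2. *$\pi\ge0$ is supported on constants, and the constant $Q_\pi$ is less than $R_0^2$;*
3. *$\nu\ge0$ and $\|\nu\|<\delta$;*
4. *for every $t\in[0,1]$, the measure $\pi+\nu+t\sigma$ is nonnegative, and is positive at every letter of the moves used in (1).*

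*Proof.* Let $\mathcal M$ be the real span of those measures $\tau$ of moves for which $Q_\tau$ is a rational multiple of $Q$. It suffices to find $\sigma\in\mathcal M$ with $Q_\sigma=Q$, and a real-valued $\pi$ as in (2), such that the negative part of $\pi+\sigma$ satisfies
$$\|(\pi+\sigma)_-\|<\delta.\tag{6}$$
Indeed, $Q_\sigma=Q$ is one rational linear equation in the coefficients of $\sigma$, so a small perturbation makes $\sigma$ and $\pi$ rational. Let $\nu$ be $(\pi+\sigma)_-$ plus a small positive rational mass at each letter of the moves used. Property (4) follows from $\pi+t\sigma=(1-t)\pi+t(\pi+\sigma)$.

Suppose that (6) cannot be achieved.

**Step 1: separation.** Consider the nonempty convex set of measures $\pi+\sigma-\mu$, where $\pi,\sigma$ are as above and $\mu\ge0$. It misses the open ball of radius $\delta$ about zero. By Hahn–Banach, some continuous linear functional $\Phi$ is at most $-1$ on this set. Write $\Phi(u)=\Phi([u])$; then $|\Phi(u)|=O(1+|u|^2)$.

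Since $\mu\ge0$ is arbitrary, $\Phi(u)\ge0$ for all $u$. We can add to $\sigma$ any multiple of an element $\tau\in\mathcal M$ with $Q_\tau=0$, so $\Phi$ vanishes on all such $\tau$. Thus, for some $\kappa$,
$$\Phi(\tau)=-\kappa t\qquad\text{whenever }\tau\in\mathcal M\text{ and }Q_\tau=tQ.$$
It follows that $\Phi(\pi)\le\kappa-1$ for every admissible $\pi$. Taking $\pi=0$ gives $\kappa\ge1$. Taking $\pi$ supported at one constant gives
$$\Phi(x)\le\kappa x^2/R_0^2\qquad(x\in\mathbb R).$$

**Step 2: averaging along the constants.** The function $\Phi$ need not be measurable, so we use an invariant mean $\mathfrak m$ on the discrete abelian group $\mathbb R/\mathbb Z$. For bounded $f:\mathbb R\to\mathbb R$ of bounded support, put
$$\mathcal I(f)=\mathfrak m\Big(x\mapsto\sum_{n\in\mathbb Z}f(x+n)\Big).$$
This functional is linear, positive and translation-invariant, and $\mathcal I(1_{[0,1)})=1$.

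Fix $0<\eta<R_0-\rho$. Let $\theta\ge0$ be a nonzero Lipschitz function supported in $[-\eta,\eta]$. A finite sum of translates of $\theta$ dominates $1_{[0,1)}$, so we can normalize $\mathcal I(\theta)=1$. Define
$$\Psi(v)=\mathcal I\big(b\mapsto\theta(b)\Phi(v+b)\big).$$
Then $0\le\Psi(v)=O(1+|v|^2)$, and
$$\Psi(x)\le\kappa(|x|+\eta)^2/R_0^2\qquad(x\in\mathbb R).\tag{7}$$
The families (4) and (5) are translation-invariant. Hence $\Psi$ sums to zero against every cube (5), and
$$\sum_u\sigma_0(u)\Psi(v+\lambda u)=-\kappa c_0\lambda^2\qquad(v\in V,\ \lambda\in\mathbb Q).\tag{8}$$
For a constant $x$ we have $\Psi(v+x)=\mathcal I(b\mapsto\theta(b-x)\Phi(v+b))$. Therefore
$$|\Psi(v+x)-\Psi(v)|=O(|x|),\tag{9}$$
uniformly for $v$ and $x$ in bounded sets.

**Step 3: $\Psi$ is continuous.** Fix $v$, and let $H$ bound $\Psi$ on the unit ball about $v$. Fix a positive integer $L$, let $w\to0$, and put $g(n)=\Psi(v+nw)$. By the cube identity and (9), the $K$th forward difference of $g$ is $O(|w|)$ for $0\le n\le KL$.

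Let $p$ be the polynomial of degree less than $K$ that agrees with $g$ at $0,\dots,K-1$. The bound on $K$th differences gives
$$\max_{0\le n\le KL}|g(n)-p(n)|\to0.$$
For small $w$, therefore, $|p|\le H+1$ at $0,L,\dots,(K-1)L$. By Lagrange interpolation, the derivative of $t\mapsto p(Lt)$ is bounded on $[0,1]$ by $C_K(H+1)$, where $C_K$ depends only on $K$. Thus
$$\limsup_{w\to0}|\Psi(v+w)-\Psi(v)|=\limsup_{w\to0}|p(1)-p(0)|\le C_K(H+1)/L.$$
As $L$ is arbitrary, $\Psi$ is continuous.

**Step 4: Gaussian interpolation.** Convolve $\Psi$ with a smooth probability density supported in the $\varepsilon$-ball of $V$. The result $\Psi_\varepsilon$ is smooth and nonnegative and satisfies (8). It and its derivatives have at most quadratic growth.

The identity $Q_{\sigma_0}=c_0Q$ says that
$$\sum_u\sigma_0(u)\,uu^{\mathsf T}=c_0\operatorname{diag}(-\rho^2,1,\dots,1).$$
Expanding (8) to second order as $\lambda\to0$ gives
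$$\tfrac12\big(-\rho^2\partial_0^2+\partial_1^2+\dots+\partial_d^2\big)\Psi_\varepsilon=-\kappa.$$
Let $\xi_0,\dots,\xi_d$ be independent standard Gaussian variables, and put
$$G_t=\big(\rho\sqrt{1-t}\,\xi_0,\ \sqrt t\,\xi_1,\dots,\sqrt t\,\xi_d\big)\in V.$$
Gaussian integration by parts gives $\frac{d}{dt}\mathbb E\Psi_\varepsilon(G_t)=-\kappa$ for $0<t<1$. Hence
$$\mathbb E\Psi_\varepsilon(G_0)=\kappa+\mathbb E\Psi_\varepsilon(G_1)\ge\kappa.$$
Let $\varepsilon\to0$. Continuity, dominated convergence and (7) give
$$\kappa\le\mathbb E\Psi(\rho\xi_0)\le\kappa(\rho+\eta)^2/R_0^2<\kappa,$$
a contradiction. ∎

## 7. Performing many moves within one group

A *replication* is a map $B:\mathbb R^n\to\mathbb R^N$ that lists every coordinate of its argument exactly $N/n$ times, in some fixed order. It also acts on words, and it preserves the *distribution* $[U]/n$ of a word $U$.

**Lemma 9.** *Let $(U_L)$ be a finite family of words of length $n$, and let $\Gamma_0\le S_n$. For each $L$, let $\mu_L$ be a probability measure such that $\mu_L-[U_L]/n$ is a rational combination of measures of moves. Assume that every letter of these moves has positive mass under both $\mu_L$ and $[U_L]$.*

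*Then there are a replication $B:\mathbb R^n\to\mathbb R^N$, a group $\Gamma\le S_N$, and words $U'_L\in V^N$ with distributions $\mu_L$, such that:*

1. *$U'_L(a_i)\in\Gamma\,BU_L(a_i)$ for all $L$ and $i$;*
2. *$B$ maps each $\Gamma_0$-orbit into a $\Gamma$-orbit;*
3. *$\Gamma$ is a 2-group if $\Gamma_0$ is, and solvable if $\Gamma_0$ is.*

*Proof.* Start with $B=\mathrm{id}$, $\Gamma=\Gamma_0$ and $U'_L=U_L$. We change one distribution at a time, preserving the three properties and all the other distributions.

Suppose that $U'_L$ currently has distribution $\mu$. Let $(W,W')$ be a move with group $\Delta$, where $W=(w_1,\dots,w_m)$. Let $\vartheta$ be rational with
$$0\le\vartheta\le\prod_{t=1}^m\mu(w_t).\tag{10}$$
Choose a positive integer $q$ with $q\vartheta\in\mathbb Z$. Let $B'$ be the replication that lists every block $(x_{l_1},\dots,x_{l_m})$, for $(l_1,\dots,l_m)\in[N]^m$, exactly $q$ times.

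The group $\Gamma$ permutes the blocks through its action on $[N]^m$, and $B'$ is equivariant for this action. Let $\Gamma'=\Delta\wr\Gamma$, with $\Delta$ acting independently inside each block. Replace $B$ by $B'B$ and $\Gamma$ by $\Gamma'$, and apply $B'$ to all the current words.

In $B'U'_L$, the proportion of blocks equal to $W$ is $\prod_t\mu(w_t)$. Replace $\vartheta qN^m$ of them by $W'$. The value of the word at each $a_i$ stays in the same $\Gamma'$-orbit. Thus the three properties persist, and the distribution becomes
$$\mu+\frac{\vartheta}{m}\big([W']-[W]\big).$$

Now write $\mu_L-[U_L]/n=\sum_e b_e([W'_e]-[W_e])$ with rational $b_e\ge0$, reversing moves if necessary. Perform $J$ rounds, in each of which every move $e$ is applied with coefficient $b_e/J$. All intermediate measures are within $O(1/J)$ of the segment from $[U_L]/n$ to $\mu_L$. On that segment, the masses of all relevant letters are bounded away from zero. So (10) holds at every step once $J$ is large enough. ∎

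## 8. Proofs of the theorems

### Proof of Theorem 1

By Lemma 3, it suffices to prove the conclusion for every $A$ satisfying $(*)$.

**Parameters.** Let $M$ be given by the Hales–Jewett theorem for $k$ and $r$. Choose $R_0\in(\rho,R)$ and a rational $\delta>0$ with
$$2M\delta\le1,\qquad R_0^2+M\delta(1+2\rho^2)<R^2.$$
Take $\sigma,\pi,\nu$ from Proposition 8. The matrix $\delta I_{d+1}-\sum_u\nu(u)uu^{\mathsf T}$ is positive definite, so it is a finite sum of matrices $vv^{\mathsf T}$. Add the corresponding unit masses $[v]$ to $\nu$. This preserves property (4) of Proposition 8 and gives
$$Q_\nu(a)=\delta(1+|a|^2)=\delta(1+\rho^2)+\delta Q(a).$$
Put $R_1^2=Q_\pi+M\delta(1+\rho^2)$.

**The Hales–Jewett cube.** Choose a common denominator $D$ and words $C,Y$ with $[C]=D\pi$ and $[Y]=D\nu$. The letters of $C$ are constants. For $w\in[k]^M$, put
$$x(w)=\big(C,Y(a_{w_1}),\dots,Y(a_{w_M})\big)\in\mathbb R^n,\qquad
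\tau(w)=\sqrt\delta\,(a_{w_1},\dots,a_{w_M}).$$
Then $|x(w)|^2=DR_1^2$.

Let $L$ be a combinatorial line with points $L(1),\dots,L(k)$ and $\ell\ge1$ variable positions. Form a word $U_L$ by using $Y$ in the variable positions and the appropriate constant blocks elsewhere. Then
$$U_L(a_i)=x(L(i)),\qquad [U_L]\ge D(\pi+\nu),\qquad |U_L(a)|^2=D\big(R_1^2+\ell\delta\,Q(a)\big).$$
Define
$$\mu_L=\frac1n\Big([U_L]+D(1-2\ell\delta)\sigma\Big).$$
Since $\sigma$ has total mass zero, Proposition 8(4) shows that the hypotheses of Lemma 9 hold. Apply that lemma to all lines, with $\Gamma_0$ trivial. We obtain $B$, a 2-group $\Gamma\le S_N$, and words $U'_L$. With $\zeta=\sqrt{n/(DN)}$ we have
$$|\zeta Bx(w)|^2=R_1^2,\qquad |\zeta U'_L(a)|^2=R_1^2+(1-\ell\delta)Q(a).\tag{11}$$

**The witness.** Let
$$X=\big\{(\zeta gBx(w),\ \tau(w)):g\in\Gamma,\ w\in[k]^M\big\}.$$
Every point of $X$ has squared norm $R_1^2+M\delta\rho^2<R^2$. The group $\Gamma$ acts on the first component, and its orbits are indexed by $[k]^M$.

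For a line $L$, consider the points
$$\big(\zeta U'_L(a_i),\ \tau(L(i))\big),\qquad i\in[k].\tag{12}$$
By Lemma 9, the $i$th point lies in the orbit indexed by $L(i)$. By (11), the affine map $\zeta U'_L$ multiplies squared distances by $1-\ell\delta$. The second component contributes the remaining factor $\ell\delta$. So (12) is a congruent copy of $A$.

Apply Proposition 4 to $X$, $\Gamma$, $R$ and $r$, obtaining $Z$. Every $r$-colouring of $Z$ yields an isometric copy of $X$ on which each orbit is monochromatic. This defines an $r$-colouring of $[k]^M$, which has a monochromatic line $L$. The image of (12) is then monochromatic. Hence $Z\to_r A$.

In particular, **every finite set satisfying $(*)$ is Ramsey**.

**The witness is Ramsey.** By the product theorem and Proposition 4(1), it now suffices to show that $X$ satisfies $(*)$. Use coordinates $(y,z)$, where $y\in\mathbb R^N$ and $z=(z_1,\dots,z_M)\in(\mathbb R^d)^M$. Define the affine map
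$$F(z)=\zeta B\big(C,Y(z_1/\sqrt\delta),\dots,Y(z_M/\sqrt\delta)\big).$$
It is an isometric embedding, since $Y$ multiplies squared distances by $D\delta$ and $\zeta B$ multiplies them by $1/D$.

For $(y,z)\in X$, the vector $y$ is a coordinate permutation of $F(z)$. Hence the measure $\sum_{l\le N}([y_l]-[F_l(z)])$ is balanced on $X$. Its associated quadratic part is $|y|^2-|z|^2$.

For each $t\le M$, the measure
$$2\delta\sum_u\sigma(u)\big[(y,z)\mapsto u(z_t/\sqrt\delta)\big]$$
is also balanced on $X$, with quadratic part $2|z_t|^2$. The sum of all these measures has quadratic part $|y|^2+|z|^2$. Thus $X$ satisfies $(*)$. ∎

### Proof of Theorem 2

Let $e:\mathbb R^d\to\mathbb R^{d'}$ be an affine isometric embedding with $e(a_i)=g_iy_0$, where the $g_i$ belong to a finite orthogonal group $G$. In the solvable case, take $G$ solvable. As noted in Section 2, $A$ satisfies $(*)$.

Fix $R_0\in(\rho,R)$ and apply Proposition 8 with a small rational $\delta<1/|G|$. The implied constants below do not depend on $\delta$.

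Extend each $u\in V$ to an affine function on $\mathbb R^{d'}$ by orthogonal projection onto $e(\mathbb R^d)$. This lifts $\nu$ to a measure $\tilde\nu$. Add unit masses at suitable linear functions so that the quadratic part of $Q_{\tilde\nu}$ is $\delta|y|^2$. Then $Q_{\tilde\nu}=O(\delta)$ on $Gy_0$. Put
$$\nu^*=\sum_f\tilde\nu(f)\sum_{g\in G}[f\circ g\circ e].$$
We have $\nu^*\ge\nu$. The polynomial $Q_{\nu^*}$ has quadratic part $|G|\delta|a|^2$ and is $O(\delta)$ on $A$.

For a common denominator $D$, form a word $U$ with $[U]=D(\pi+\nu^*)$, consisting of constants and blocks $(f\circ g\circ e)_{g\in G}$. Let $n$ be its length. At $a_i$, such a block equals $(f(gg_iy_0))_{g\in G}$. Thus all the $U(a_i)$ lie in one orbit of the group $\Gamma_0$ of simultaneous right translations in the blocks.

Apply Lemma 9 to $U$ and $\Gamma_0$, with target distribution
$$\frac1n\Big([U]+D(1-|G|\delta)\sigma\Big).$$
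We obtain a word $U'\in V^N$ whose values on $A$ lie in a single orbit of a group $\Gamma\le S_N$. This group is solvable if $G$ is.

For $\zeta=\sqrt{n/(DN)}$, the polynomial $|\zeta U'(a)|^2$ has quadratic part $|a|^2$, so $\zeta U'$ is an isometric embedding. On $A$, this polynomial equals $Q_\pi+O(\delta)$, which is less than $R^2$ for small $\delta$. The orbit $\Gamma\zeta U'(a_1)$ is the required transitive set. ∎
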